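\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{exa}{Example}[section]
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\FF{\mathbb F}\def\Ad{\mathbb A}
\def\cS{\mathcal S}\def\cW{\mathcal W}\def\cJ{\mathcal J}\def\cQ{\mathcal Q}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cF{\mathcal F}
\def\fun{{\sf f}}\def\nn{{\sf n}}\def\fm{\mathfrak m}\def\bx{\bar x}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{center}
{\LARGE\bf Relations in the Hall algebra of a number field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
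\end{center}

\begin{abstract}
We consider the Hall algebra of Schwartz functions on the spaces of Arakelov vector bundles over an arbitrary number field. We prove that it is generated by cusp forms subject only to explicit quadratic and cubic relations, and we identify it with a shuffle algebra defined by wheel conditions at the zeros of Rankin--Selberg $L$-functions. In particular, the Schwartz completion of the spherical Hall algebra of $\overline{\Spec\ZZ}$ needs no relations of degree greater than three. No hypothesis on the zeros is used.
\end{abstract}

\section{Introduction}

Kapranov \cite{Kap} observed that unramified automorphic forms for all the groups $GL_n$ over a function field form an associative algebra, the Hall algebra of the corresponding curve. The product is the formation of Eisenstein series, and cusp forms serve as generators. The functional equations become quadratic relations similar to those between the currents of a quantum affine algebra. This raises the problem of finding all the remaining relations. For the spherical subalgebra of an elliptic curve it was solved in \cite{Sch}. The shuffle realization \cite{KSV1} and the description of shuffle algebras by wheel conditions \cite{Neg} then led to a theorem of Negu\c t, Sala and Schiffmann \cite{NSS}: for any curve, quadratic and cubic relations suffice for the algebra generated by the absolutely cuspidal eigenforms.

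The arithmetic version, in which vector bundles are replaced by Euclidean lattices, was studied by Kapranov, Schiffmann and Vasserot \cite{KSV2}. They identified the subalgebra generated in rank one with a shuffle algebra built from the Riemann zeta function. They also described, in a suitable completion, its relations of degrees two and three, and found that the new cubic relations correspond to the nontrivial zeros of $\zeta(s)$. The shuffle realization was extended to fields of class number one in \cite{LM}. As far as we know, it has remained open whether new relations appear in higher degrees, even for this subalgebra over $\QQ$. Nor was any presentation known which includes cusp forms of higher rank.

The proof in \cite{NSS} works with Laurent polynomials, which is possible because an $L$-function of a curve has finitely many zeros. Over a number field there are infinitely many zeros, with no known uniform bound on their multiplicities and no known separation. Moreover, the problem concerns entire functions with growth conditions, so that it is not enough to solve it near each point.

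The purpose of this paper is to solve the problem for the whole unramified Hall algebra of any number field. We work with Schwartz functions in the sense of \cite{Cas1}. Some completion of the compactly supported functions is unavoidable, because the coefficients of the functional equations are not of exponential type. We show that every Schwartz function is an integral of Eisenstein series, and that every relation between such integrals is a finite sum of quadratic and cubic ones (Proposition~\ref{main}). No closure has to be taken in either statement. We also obtain an explicit Paley--Wiener description of the Schwartz space for all $GL_n$. Descriptions of this kind for $SL_2$ go back to Casselman \cite{Cas2}.

First we replace the $L$-functions by polynomials with indeterminate coefficients and solve the resulting algebraic problem on a semialgebraic open set. Here we use the filtration by strings, as in \cite{FHHSY}, and the method of leading words, as in \cite{Lec,Neg}. Our cubic relation is modelled on that of \cite{NSS}, but the theorems of \cite{Neg,NSS} are not used. Then we recover the $L$-functions by interpolation, so that the coefficients become functions of the spectral parameters. The Koszul complex method of H\"ormander \cite{Hor} shows that this substitution preserves exactness. Individual zeros never enter the estimates, which rest on Brumley's lower bound \cite{Bru} at the edge of the critical strip.

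\subsection{Notations}

Let $\FF$ be a number field with adele ring $\Ad$, and let $\mathbf K_n$ be the standard maximal compact subgroup of $GL_n(\Ad)$. Put
\[
X_n=GL_n(\FF)\backslash GL_n(\Ad)/\mathbf K_n .
\]
For $\FF=\QQ$ this is the space of Euclidean lattices of rank $n$. Let $H_n$ be the Schwartz space of $X_n$. It consists of the smooth $\mathbf K_n$-invariant functions on $GL_n(\FF)\backslash GL_n(\Ad)$ which decrease, with all their right derivatives, faster than any power of the height $\|g\|$. The Hall algebra is $H=\bigoplus_{n\ge0}H_n$, where $H_0=\CC$, with the product
\begin{equation}\label{hall}
(\Phi*\Psi)(g)=\sum_{\gamma\in P(\FF)\backslash GL_{n+m}(\FF)}\big(\delta_P^{1/2}\,\Phi\otimes\Psi\big)(\gamma g),\qquad \Phi\in H_n,\quad\Psi\in H_m .
\end{equation}
Here $P$ is the standard parabolic subgroup with Levi factor $GL_n\times GL_m$, and $\delta_P$ is its modulus. Functions are extended from the Levi factor by the Iwasawa decomposition. Haar measures are chosen compatibly with this decomposition, giving volume one to $\mathbf K_n$ and to the adelic quotients of unipotent radicals.

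Let $\Pi_d$ be the set of cuspidal automorphic representations of $GL_d(\Ad)$ which have a $\mathbf K_d$-fixed vector and whose central character is trivial on $\RR_{>0}$. We call $d$ the rank and put $\Pi=\bigsqcup_d\Pi_d$. Denote by $\tilde\pi$ the contragredient of $\pi$. The spherical vectors $\phi_\pi$ are normalized by $\phi_{\tilde\pi}=\overline{\phi_\pi}$ and
\[
\int_{X_d}|\phi_\pi|^2\,a(\log|\det|)=\int_\RR a(t)\,dt .
\]
Let $|\pi|$ be $2$ plus the sum of the absolute values of the archimedean Langlands parameters of $\pi$.

For $x=(\pi_x,s_x)\in\Pi\times\CC$ we write
\[
\phi_x=\phi_{\pi_x}|\det|^{s_x},\qquad x+t=(\pi_x,s_x+t),\qquad x^\vee=(\tilde\pi_x,-s_x).
\]
We put $\delta_{xy}=1$ if $\pi_x=\pi_y$, and $\delta_{xy}=0$ otherwise. For a tuple $\bx=(x_1,\dots,x_k)$ with $x_i=(\pi_i,s_i)$ let
\[
N=\sum_i\big(|\pi_i|+|s_i|\big).
\]
The letter $N$ denotes the analogous sum for any other collection of representations and complex variables. A \emph{tube} is a set on which the ranks and all $\re s_i$ are bounded. A function is \emph{moderate} if in each tube it is bounded by some power $N^C$. It is \emph{rapidly decreasing} if in each tube it is $O(N^{-M})$ for all $M$. Constants $C$ may depend on $\FF$ and on the tube, and may change from line to line.

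We denote by $\cS_k$ the space of rapidly decreasing functions on $(\Pi\times\CC)^k$ which are entire in $s_1,\dots,s_k$ and vanish for all but finitely many tuples of ranks. Its part of any fixed total rank is a Fr\'echet space. Finally, for a function $a$ of two arguments, a tuple $\bx$, and two sets $\alpha,\beta$ we abbreviate
\begin{equation}\label{short}
a(\bx)=\prod_{i<j}a(x_i,x_j),\qquad a(\alpha,\beta)=\prod_{x\in\alpha}\prod_{y\in\beta}a(x,y).
\end{equation}

\section{Formulas for Eisenstein series}

In this section we collect what is needed from the theory of automorphic forms, and normalize the $L$-functions so that they have polynomial size.

\subsection{Rankin--Selberg functions}

The following facts are reviewed in \cite[Section 1]{Bru}. Let $L_{\pi\pi'}(u)=L(u,\pi\times\tilde\pi')$, and let $\Lambda_{\pi\pi'}(u)$ be the completed function, including the power of the discriminant. The Euler product converges absolutely for $\re u>1$, and $L_{\pi\pi'}^{\pm1}$ is bounded in terms of the ranks for $\re u\ge3$. The archimedean factor has the form $\prod_j\Gamma_\RR(u+b_j)$, where $|\re b_j|\le1-\theta$ with $\theta>0$ depending only on the ranks. Exchanging $\pi$ and $\pi'$ conjugates the $b_j$. We have
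\[
\Lambda_{\pi\pi'}(u)=\epsilon_{\pi\pi'}\Lambda_{\pi'\pi}(1-u),\qquad |\epsilon_{\pi\pi'}|=1,\qquad\epsilon_{\pi\pi}=1.
\]
Choose constants of modulus one with $\kappa_{\pi\pi'}\epsilon_{\pi\pi'}=\kappa_{\pi'\pi}$. Then
\[
\xi_{\pi\pi'}(u)=\kappa_{\pi\pi'}\big(u(u-1)\big)^{\delta_{\pi\pi'}}\Lambda_{\pi\pi'}(u)
\]
is entire of order one, and $\xi_{\pi\pi'}(u)=\xi_{\pi'\pi}(1-u)$.

To remove the exponential decay of the gamma factors we use the even entire function
\[
\vartheta(u)=\frac{\sqrt\pi}{4}\int_\RR|t|\,e^{(u-it)^2}dt .
\]
Since $\int_\RR e^{(u-it)^2}dt=\sqrt\pi$, the difference $\vartheta(u)-\frac\pi4|\im u|$ is bounded in vertical strips. Put $\vartheta_{\pi\pi'}(u)=\sum_j\vartheta(u+i\im b_j)$, so that $\vartheta_{\pi\pi'}(u)=\vartheta_{\pi'\pi}(-u)$, and define
\begin{equation}\label{Zdef}
Z_{\pi\pi'}(u)=\xi_{\pi\pi'}(u)\,e^{\vartheta_{\pi\pi'}(u-1/2)}=Z_{\pi'\pi}(1-u).
\end{equation}

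\begin{prop}\label{bounds}
The function $Z_{\pi\pi'}(u)$ is moderate. In every tube one has $|Z_{\pi\pi'}(u)|\ge N^{-C}$ whenever $\re u\notin(0,1)$.
\end{prop}

\begin{proof}
Fix $A\ge3$ and omit the indices. By Stirling's formula, $|Z(u)|$ and $|(u-1)^{\delta}L(u)|$ differ by a factor between $N^{-C}$ and $N^C$ for $1\le\re u\le A$. This gives both bounds for $3\le\re u\le A$, and by \eqref{Zdef} also for $\re u=1-A$. The upper bound at an intermediate point $u_0$ follows from the maximum principle applied to $Z(u)e^{(u-u_0)^2}$.

Consider the lower bound at $u=1+it$. For $\pi\ne\pi'$ it is Theorem 5 of \cite{Bru}, which states that $|L(1+it)|\ge N^{-C}$. For $\pi=\pi'$, Theorem 3 of \cite{Bru} bounds the residue of $L$ at $1$ from below by $N^{-C}$. Since $Z'$ is moderate, this settles the range $|t|\le N^{-C'}$ for large $C'$.

For the other $t$ we repeat Brumley's argument. The series $L(u)^2L(u+it)L(u-it)$ is the Rankin--Selberg square of $\pi\boxplus\pi|\det|^{it}$. By \cite[Lemma 2]{Bru}, the sum of its coefficients with a fixed smooth cutoff to norms of size $Y$ is at least $1$ for large $Y$. Write this sum as a Mellin integral, move the contour to $\re u=-1$, and take for $Y$ a large power of $N$. Then the residues at $1$ and $1\pm it$ contribute at least $1/2$. Each of them is at most $N^C(1+t^{-2})|L(1+it)|$, which gives the required bound.

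Finally, apply the maximum principle to $e^{(u-u_0)^2}/Z(u)$ in the strip $1\le\re u\le3$. This is legitimate because $|\xi(u)|\ge\exp(-|u|^{3/2})$ on arbitrarily large circles, as for any nonzero entire function of order one. The region $\re u\le0$ is covered by \eqref{Zdef}.
\end{proof}

For $x,y\in\Pi\times\CC$ and $u=s_x-s_y$ we set $Z(x,y)=Z_{\pi_x\pi_y}(u)$ and
\begin{equation}\label{kernels}
\nn(x,y)=(u+1)^{\delta_{xy}},\qquad \fun(x,y)=\Big(\frac{u+1}{u}\Big)^{\delta_{xy}},\qquad \Omega=Z\nn,\qquad\omega=Z\fun .
\end{equation}
The functional equation takes the form
\begin{equation}\label{FE}
Z(x,y)=Z(y,x-1).
\end{equation}
We also need $\eta(x,y)=\exp\big(\vartheta_{\pi_x\pi_y}(u-\frac12)-\vartheta_{\pi_x\pi_y}(u)\big)$. Both $\eta$ and $\eta^{-1}$ are bounded in tubes, and the definitions give
\begin{equation}\label{cfun}
\frac{\Lambda_{\pi_x\pi_y}(u)}{\Lambda_{\pi_x\pi_y}(u+1)}=\frac{\omega(x,y)/\eta(x,y)}{\omega(y,x)/\eta(y,x)} .
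\end{equation}

\subsection{Integrals of Eisenstein series}

We call $\bx$ \emph{dominant} if all $\re(s_i-s_{i+1})$ are large enough in terms of the ranks. For such $\bx$ the product \eqref{hall} defines the absolutely convergent Eisenstein series $E(\bx)=\phi_{x_1}*\dots*\phi_{x_k}$. For $f\in\cS_k$ put
\begin{equation}\label{Eis}
\Eis f=\sum_{\pi_1,\dots,\pi_k}\int f(\bx)\,\eta(\bx)E(\bx)\,\frac{ds_1\cdots ds_k}{(2\pi i)^k},
\end{equation}
where the integral is over a dominant vertical contour. The factor $\eta(\bx)$ is only a convenience, since multiplication by it is an automorphism of $\cS_k$. Up to this automorphism, $\Eis$ is the homomorphism to $H$ from the completed free algebra $\bigoplus_k\cS_k$ on the space $\cS_1$ of cuspidal Schwartz functions.

We use three standard facts, for which we refer to \cite[I.2, II.1]{MW}, \cite{Cas1} and \cite[Section 2]{BPCZ}. Recall in this connection that $\sup|\phi_\pi|$ grows polynomially in $|\pi|$, and that the number of $\pi\in\Pi_d$ with $|\pi|\le T$ grows polynomially in $T$ \cite{Don}.

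\begin{itemize}
\item[(E1)] For dominant $\bx$ in a tube one has $|E(\bx)(g)|\le N^C\|g\|^C$. The function $E(\bx)$ is an eigenfunction of the Casimir operator, with eigenvalue of size comparable to $N^2$ when $N$ is large.

\item[(E2)] The maps $\Eis:\cS_k\to H$ are continuous, and their images span a dense subspace of each $H_n$. (A functional annihilating the images becomes, after convolution, a function of uniform moderate growth whose constant terms are orthogonal to cusp forms. A minimal nonzero constant term would itself be cuspidal, so this function is zero.)

\item[(E3)] The cuspidal part of the constant terms of $E(\bx)$ is a sum over the permutations of $\phi_{x_1}\otimes\dots\otimes\phi_{x_k}$. Each inverted pair $x,y$ contributes the factor \eqref{cfun}, by the formula of Gindikin--Karpelevich and Langlands \cite{Lan}.
\end{itemize}

For $\Phi\in H$ and dominant $\bx^\vee=(x_1^\vee,\dots,x_k^\vee)$ of total rank $n$ define
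\begin{equation}\label{transform}
\widehat\Phi(\bx)=\frac{\omega(\bx)}{\eta(\bx)}\int_{X_n}\Phi\cdot E(\bx^\vee).
\end{equation}
Unfolding this integral and using (E3), we find for $f\in\cS_k$
\begin{equation}\label{Sh}
\widehat{\Eis f}=\Sh f,\qquad(\Sh f)(\bx)=\sum_{\sigma\in S_k}f(\bx_\sigma)\,\omega(\bx_\sigma),
\end{equation}
where $\bx_\sigma=(x_{\sigma(1)},\dots,x_{\sigma(k)})$. On tuples of length different from $k$ the transform of $\Eis f$ is zero.

\section{Relations and wheel conditions}

Here we write down the relations and the conditions which will turn out to describe the kernel and the image of $\Sh$. We begin with a division property that is used throughout.

\begin{prop}\label{division}
Let $g$ be a rapidly decreasing (resp.\ moderate) entire function, and let $u=s_i-s_j+t$ with $i\ne j$ and $t\in\ZZ$. If $g$ is divisible by $u$ or by $Z_{\pi_i\pi_j}(u)$ as an entire function, then the quotient is rapidly decreasing (resp.\ moderate).
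\end{prop}

\begin{proof}
Denote the divisor by $Z(u)$ in both cases, and vary only $s_i$. Given $u$ with $|\re u|\le A$, take the circle of radius $2(A+3)$ centered at $3+i\im u$. We have $|Z|\le N^C$ on the circle and $|Z|\ge N^{-C}$ at its center. By Jensen's inequality, the nonnegative function $\log(N^C/|Z|)$ has mean at most $2C\log N$ on the circle. The Poisson kernel of the point $u$ is at most $3$, and $\log|g/Z|$ is subharmonic. Hence $|g/Z|$ at $u$ is at most $N^{6C}$ times the maximum of $|g|$ on the circle.
\end{proof}

For $g\in\cS_k$ we denote by $g\,[\bx_\sigma]$ the element $f\in\cS_k$ such that $f(\bx_\sigma)=g(\bx)$. Thus a bracket indicates the order in which the cusp forms are multiplied. Dots will stand for arguments which stay in place. The \emph{quadratic relations} are the elements
\begin{equation}\label{quad}
g\cdot\Big(\Omega(y,x)\,[\dots x,y\dots]-(-1)^{\delta_{xy}}\Omega(x,y)\,[\dots y,x\dots]\Big),\qquad g\in\cS_k .
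\end{equation}
They express the functional equations of the Eisenstein series. The \emph{cubic relations} are the elements
\begin{equation}\label{cubic}
\begin{split}
g\cdot\Big(&Z(z,x)\nn(y,z)\Omega(y,x)\,[\dots x,z,y\dots]-Z(z,x)\nn(x,y)\Omega(z,y)\,[\dots y,x,z\dots]\\
&-(-1)^{\delta_{xy}}\nn(x,y)\nn(y,z)\Omega(x,z)\,\frac{Z(x,y)-Z(y,z)}{s_x-s_z-1}\,[\dots z,y,x\dots]\Big),
\end{split}
\end{equation}
where $g\in\cS_k$ vanishes unless $\pi_x=\pi_z$. The fraction is entire by \eqref{FE} and moderate by Proposition~\ref{division}. Let $\cQ_k$ be the linear span of the elements \eqref{quad}, and let $\cJ_k$ be the linear span of \eqref{quad} and \eqref{cubic}.

We denote by $\cW_k\subset\cS_k$ the closed subspace of symmetric functions $G$ satisfying the \emph{wheel condition}
\begin{equation}\label{wheel}
G(x,x-1,y,x_4,\dots,x_k)\ \text{ is divisible by }Z(x,y)\text{ as an entire function.}
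\end{equation}
For $k\le2$ this condition is empty.

\begin{prop}\label{easy}
We have $\Sh(\cS_k)\subset\cW_k$ and $\Sh(\cJ_k)=0$.
\end{prop}

\begin{proof}
The simple poles at $s_i=s_j$ cancel in the sum \eqref{Sh}, so $\Sh f\in\cS_k$ by Proposition~\ref{division}. Substitute the arguments of \eqref{wheel}. Since $\fun(x-1,x)=0$, only the terms in which $x$ precedes $x-1$ survive. In such a term either $x$ precedes $y$, or $y$ precedes $x-1$. By \eqref{FE} the term contains $Z(x,y)$ in both cases. The denominators are coprime to this factor, because $Z$ has no integer zeros.

To prove the second statement, replace each bracket $[\bx_\sigma]$ by $\omega(\bx_\sigma)$. Then \eqref{quad} vanishes by \eqref{kernels}. Apart from $g$ and the common factors involving other arguments, the three terms of \eqref{cubic} become
\[
(-1)^{\delta_{xy}}\omega(x,z)\omega(z,y)\omega(y,x)\,Z(z,x)\nn(x,y)\nn(y,z)
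\]
multiplied by $Z(x,y)$, by $-Z(y,z)$ and by $Z(y,z)-Z(x,y)$, respectively. Their sum is zero.
\end{proof}

\section{The polynomial model}\label{model}

This section is purely algebraic. We replace $\Pi$ by a set of colors $\{1,\dots,r\}$ and call a pair $x=(a,s)$, consisting of a color and a complex number, a \emph{letter}. We replace the $L$-functions by the general family of polynomials $Z_{ab}(u)$ of degree less than a fixed positive bound, subject to $Z_{ab}(u)=Z_{ba}(1-u)$. Let $c$ be linear coordinates on the space of such families. We allow $c$ to include extra variables on which the $Z_{ab}$ do not depend. The notation \eqref{kernels} is kept.

Fix the multiplicities $n_1,\dots,n_r$ of the colors, with sum $k$, and put $W=\prod_aS_{n_a}$. Let $V$ be the space of functions of $k$ letters with these multiplicities which are polynomial in $s_1,\dots,s_k$ and $c$. It is a module over its subring of symmetric functions
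\[
R=R^0[c],\qquad R^0\cong\CC[s_1,\dots,s_k]^W .
\]
Formula \eqref{Sh} defines an $R$-linear map $\Sh:V\to R$, whose image is an ideal $I$. Let $J\subset\ker\Sh$ be the submodule spanned by \eqref{quad} and \eqref{cubic} with $g\in V$.

A maximal ideal of $R$ is a multiset of $k$ letters together with a value $c^0$ of $c$. We call this point \emph{admissible} if, for any two members $x,y$ of the multiset,
\begin{equation}\label{adm}
Z(x,y)\big|_{c=c^0}\ne0\quad\text{whenever}\quad\re(s_x-s_y)\notin(0,1).
\end{equation}
We will determine $I$ and $\ker\Sh$ near the admissible points.

\subsection{Specialization to strings}

A \emph{string} with top $x$ and length $\ell$ is the sequence $(x,x-1,\dots,x-\ell+1)$. A \emph{type} $\mu$ is a collection of partitions of $n_1,\dots,n_r$. To each of its parts we attach a string $\alpha$ of the corresponding color and length $\ell_\alpha$, whose top has a variable coordinate $\nu_\alpha$. Substitution of these strings gives a homomorphism
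\[
\varphi_\mu:R\to R_\mu=R^0_\mu[c],\qquad R^0_\mu=\CC[\nu]^{W_\mu},
\]
where $W_\mu$ permutes the strings of equal color and length. It makes $R_\mu$ a finite $R$-module.

Put $h(\mu)=\sum_\alpha\ell_\alpha(\ell_\alpha-1)/2$, and order the types totally so that $h(\lambda)>h(\mu)$ implies $\lambda\succ\mu$. The ideals
\[
F_\mu=\bigcap_{\lambda\succ\mu}\ker\varphi_\lambda
\]
form an increasing filtration of $R$ with successive quotients $\varphi_\mu(F_\mu)$. Here we use that $\varphi_\mu$ is the identity for the smallest type.

For two strings of the same color, with $u=\nu_\alpha-\nu_\beta$ and $m=\min(\ell_\alpha,\ell_\beta)$, the double product of $\fun$ telescopes:
\begin{equation}\label{tele}
\fun(\alpha,\beta)=\frac{\Delta_{\alpha\beta}}{\prod_{i=0}^{m-1}(u-\ell_\alpha+1+i)},\qquad\Delta_{\alpha\beta}=\prod_{i=0}^{m-1}(u+\ell_\beta-i).
\end{equation}
Let $\Delta_\mu$ be the product of $\Delta_{\alpha\beta}$ over ordered pairs of different strings of the same color.

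For two strings of arbitrary colors with $\ell_\alpha\ge\ell_\beta$, let $\alpha^-$ be $\alpha$ without its last letter, and let $\alpha^+$ be $\alpha$ without its top. Using \eqref{FE}, put
\begin{equation}\label{Dab}
D_{\alpha\beta}=Z(\alpha^-,\beta)=Z(\beta,\alpha^+).
\end{equation}
If the lengths are equal, then $Z(\alpha^-,\beta)=Z(\alpha,\beta^+)$, because the same differences occur on both sides. So in this case $D_{\alpha\beta}=D_{\beta\alpha}$. Let $D_\mu$ be the product of \eqref{Dab} over unordered pairs of strings. Both $\Delta_\mu$ and $D_\mu$ belong to $R_\mu$.

\begin{prop}\label{filtr}
We have $\varphi_\mu(F_\mu)=\Delta_\mu R_\mu$ and
\begin{equation}\label{incl}
\varphi_\mu(I\cap F_\mu)\subset D_\mu\Delta_\mu R_\mu .
\end{equation}
\end{prop}

\begin{proof}
On the hyperplane $u+\ell_\beta-i=0$, where $0\le i<m$, the letters of $\alpha$ and $\beta$ can be regrouped into strings of lengths $\ell_\alpha+\ell_\beta-i$ and $i$. This increases $h$. The linear factors of $\Delta_\mu$ are pairwise nonproportional, and therefore $\varphi_\mu(F_\mu)\subset\Delta_\mu R_\mu$.

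It is enough to prove equality for $R^0$. The maps $\varphi_\mu$ do not increase the degree. So equality follows if $R^0$ and $\bigoplus_\mu\Delta_\mu R^0_\mu$ have the same dimension in degrees $\le d$ for every $d$. This is the product over the colors of the identities
\[
\sum_{\mu\vdash n}\frac{q^{\sum_{\alpha\ne\beta}\min(\ell_\alpha,\ell_\beta)}}{\prod_\ell(q)_{m_\ell}}=\frac1{(q)_n},\qquad(q)_n=\prod_{j=1}^n(1-q^j),
\]
where $m_\ell$ is the number of parts equal to $\ell$. This classical identity counts, by Jordan type, the $Q^{n^2-n}$ nilpotent matrices over a field with $Q=q^{-1}$ elements \cite{FH}.

In a nonzero term of $\varphi_\mu(\Sh f)$ each string appears in its own order, since $\fun(x-1,x)=0$. Take $x\in\alpha^-$ and $y\in\beta$. If $x$ precedes $y$, select the factor $Z(x,y)$ of this term. Otherwise select $Z(y,x-1)$, which is equal to it. No factor is selected twice. Hence the term is $D_\mu$ times a polynomial, divided by linear forms in $\nu$. The polynomial $D_\mu$ is coprime to all such forms, because it equals $1$ when all $Z_{ab}=1$. Thus $D_\mu$ divides $\varphi_\mu(\Sh f)$ and is coprime to $\Delta_\mu$, which gives \eqref{incl}.
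\end{proof}

\subsection{Standard words}

For the rest of the section we fix an admissible point and complete all modules at it. Completion is exact, and we denote it by a hat. A \emph{word} is a sequence of letters forming the given multiset. We have $\widehat V=\bigoplus_wO_w$, where $O_w$ is the ring of formal power series in $s_1,\dots,s_k,c$ at the word $w$ and at $c^0$.

A \emph{decomposition} $\fm$ is a multiset of strings whose union is the given multiset. Let $S_\fm$ be the group permuting its equal strings. Let $O_\fm$ be the ring of $S_\fm$-invariant formal series in $\nu,c$ at the corresponding point. Then $\widehat R_\mu$ is the product of the rings $O_\fm$ over the decompositions of type $\mu$. We denote the components of $\varphi_\mu$ by $\varphi_\fm$.

Order the letters lexicographically by $\re s$, $\im s$ and the color, and then order the words lexicographically. The \emph{standard word} $w(\fm)$ is obtained by writing the strings of $\fm$ one after another with weakly increasing tops, the longer string first when the tops are equal. We call these strings its blocks. They are recovered by cutting the word between any neighbors $x,y$ with $y\ne x-1$. Hence different decompositions have different standard words.

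\begin{exa}
Take three letters $x-1<y<x$. There are two decompositions, with standard words $(x-1,y,x)$ and $(y,x,x-1)$. Quadratic relations will turn each of $(x-1,x,y)$, $(y,x-1,x)$ and $(x,y,x-1)$ into a smaller word. The remaining word $(x,x-1,y)$ is the one for which the cubic relation is used.
\end{exa}

For $f\in O_{w(\fm)}$, let $f|_\fm$ be the result of substituting the strings with variable tops into the blocks. Let $v_\fm$ be the product of $\nu_\alpha-\nu_\beta$ over the pairs of equal blocks with $\alpha$ before $\beta$.

\begin{prop}\label{leading}
Let $\fm$ be a decomposition of type $\mu$.
\begin{itemize}
\item[(i)] If $f\in O_w$ and $w<w(\fm)$, then $\varphi_\fm(\Sh f)=0$.
\item[(ii)] If $f\in O_{w(\fm)}$, then $\varphi_{\fm'}(\Sh f)=0$ for every $\fm'\ne\fm$ of type $\succeq\mu$.
\item[(iii)] There is an invertible series $e_\fm$ such that for $f\in O_{w(\fm)}$
\begin{equation}\label{lead}
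\varphi_\fm(\Sh f)=\frac{D_\mu\Delta_\mu}{v_\fm}\sum_{\tau\in S_\fm}\operatorname{sgn}(\tau)\,\tau\big(e_\fm\,f|_\fm\big).
\end{equation}
\end{itemize}
In particular, \eqref{incl} becomes an equality after completion at any admissible point.
\end{prop}

\begin{proof}
For $f\in O_w$, the nonzero terms of $\varphi_\fm(\Sh f)$ come from the ways of writing $w$ as a shuffle of the strings of $\fm$. Let $t$ and $\ell$ be the top and the length of the first block of $w(\fm)$.

(i) Suppose that such a shuffle $w$ satisfies $w\le w(\fm)$. Its first letter is a top, hence equals $t$. If $w$ starts with $t,\dots,t-j+1$, where $j<\ell$, then its next letter either continues the same string or is a top $\ge t$. The second case contradicts $w\le w(\fm)$. So $w$ starts with a whole string of top $t$ and length $\ell$. Removing this string and repeating, we get $w=w(\fm)$.

(ii) Write $w(\fm)$ as a shuffle of the strings of some $\fm'$ of type $\mu'$. For a position $p$, let $t(p)$ be the top of its block, and let $t'(p)$ be the top of its string in $\fm'$. The letter $t'(p)$ occupies a position $p'\le p$, and so
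\[
t'(p)\le t(p')\le t(p).
\]
Now $h(\mu)$ is the sum over $p$ of the distances from the letter at $p$ to $t(p)$, and likewise for $h(\mu')$. Therefore $h(\mu')\le h(\mu)$, with equality only if $t'(p)=t(p)$ for all $p$.

In the case of equality, all letters of the first block belong to the string which starts at the first position. This string cannot continue, since its next letter $t-\ell$ would lie in a longer block with top $t$. By induction, the strings of the shuffle are exactly the blocks. This proves (ii).

(iii) The same argument shows that $\varphi_\fm(\Sh f)$ is the sum over $S_\fm$ of the images of $(f\omega)|_\fm$. By \eqref{adm}, the factors of $\omega$ inside one block are invertible. Let $\alpha$ precede $\beta$, so that $\re u\le0$ at our point.

By \eqref{Dab}, $Z(\alpha,\beta)$ is the factor of $D_\mu$ belonging to this pair, times a complementary factor. The latter is $Z(x,\beta)$ with $x$ the last letter of $\alpha$ if $\ell_\alpha\ge\ell_\beta$. Otherwise it is $Z(\alpha,y)$ with $y$ the top of $\beta$. All differences in it have nonpositive real part, so it is invertible.

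If the colors agree, then $\Delta_{\beta\alpha}$ is invertible too, since its zeros have $u\ge1$. The denominator in \eqref{tele} can vanish only if $u=0$ and $\ell_\alpha\le\ell_\beta$. By the definition of $w(\fm)$ this means that the blocks are equal, and then the zero is simple. Thus
\begin{equation}\label{unit}
\omega|_\fm=D_\mu\Delta_\mu\,e_\fm/v_\fm
\end{equation}
with invertible $e_\fm$, and \eqref{lead} follows.

Taking $f|_\fm=g\,v_\fm/e_\fm$ with $g\in O_\fm$, we see that the expressions \eqref{lead} fill $D_\mu\Delta_\mu O_\fm$. Together with (ii) this gives the last statement.
\end{proof}

We call $f\in O_w$ \emph{reducible} if $w$ is not standard, or if $w=w(\fm)$ and $\varphi_\fm(\Sh f)=0$. Put $O_{<w}=\bigoplus_{w'<w}O_{w'}$.

\begin{prop}\label{reduce}
If $f\in O_w$ is reducible, then $\Sh f\in\Sh(O_{<w})$.
\end{prop}

\begin{proof}
Go down through the types, subtracting at each step the elements supplied by \eqref{incl} and Proposition~\ref{leading}(ii),(iii). This gives
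\[
\Sh f=\sum_\fm\Sh f_\fm,\qquad f_\fm\in O_{w(\fm)},
\]
where for each $\fm$ either $f_\fm=0$ or $\varphi_\fm(\Sh f_\fm)\ne0$. If some $f_\fm$ are nonzero, take the one with the largest standard word. By Proposition~\ref{leading}(i), $\varphi_\fm(\Sh f)=\varphi_\fm(\Sh f_\fm)\ne0$, and hence $w(\fm)\le w$. Equality is excluded because $f$ is reducible.
\end{proof}

\subsection{Straightening}

\begin{prop}\label{straight}
At an admissible point the kernel of $\Sh:\widehat V\to\widehat R$ equals $\widehat J$.
\end{prop}

\begin{proof}
By Proposition~\ref{leading}(i), the component of an element of the kernel at its largest word is reducible. There are finitely many words, so it suffices to prove that
\begin{equation}\label{goal}
\text{every reducible }f\in O_w\text{ lies in }O_{<w}+\widehat J .
\end{equation}
We do this in four steps.

\textbf{1.} Let $x,y$ be neighbors in a word, in this order. If $\Omega(y,x)$ is invertible, then \eqref{quad} allows us to exchange them, whatever the coefficient. By \eqref{adm} this is possible in the following two cases:
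\[
\text{(a)}\quad y<x\ \text{ and }\ y\ne x-1;\qquad\qquad\text{(b)}\quad\re s_y\ge\re s_x+1 .
\]

\textbf{2.} Suppose that all the letters lie in one coset $x+\ZZ$. We claim that the kernel is then spanned by quadratic relations. Using (b), we move any element to the weakly decreasing word $w$. On this word $\omega=e/v$, where $e$ is invertible and $v$ is the product of $s_i-s_j$, $i<j$, over the pairs of equal letters. So $\Sh f=0$ means that the antisymmetrization of $ef$ over the stabilizer of $w$ vanishes.

It follows that $ef=\sum_ig_i$, where the letters at the positions $i,i+1$ are equal and $g_i$ is symmetric in $s_i,s_{i+1}$. The series $e/\Omega(x_i,x_{i+1})$ has the same symmetry, and $\Omega(x_i,x_{i+1})\Omega(x_{i+1},x_i)$ is symmetric and invertible. Hence $g_i/e$ is a symmetric multiple of $\Omega(x_{i+1},x_i)$. For equal letters these multiples are precisely the elements \eqref{quad}, which proves the claim.

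Together with Proposition~\ref{reduce} this gives \eqref{goal} for one coset. We can apply this result to a consecutive subword of an arbitrary word, by including the variables of the other positions among the extra variables $c$. Thus $f\in O_{<w}+\widehat J$ whenever $f$ is reducible with respect to a consecutive subword lying in one coset.

\textbf{3.} Let $w$ be nonstandard. Cut it into strings between all neighbors $x,y$ with $y\ne x-1$. Some adjacent pieces $\alpha,\beta$ are in the wrong order. If they lie in one coset, then Step 2 applies to the nonstandard subword $\alpha\beta$.

Otherwise the top $y$ of $\beta$ is smaller than the top of $\alpha$ and is not in its coset. If $y$ is smaller than the last letter of $\alpha$, then (a) gives a smaller word. If not, then $z<y<x$ for two consecutive letters $x$ and $z=x-1$ of $\alpha$. Using (b), move $y$ to the left until it directly follows $z$. This does not change the word up to and including $x,z$.

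The first coefficient in \eqref{cubic} is now invertible. Indeed, $Z(z,x)$ and $Z(y,x)$ are invertible by \eqref{adm}, and the factors $\nn$ are invertible because $y\notin x+\ZZ$. So we can replace $(x,z,y)$ by $(y,x,z)$ and $(z,y,x)$. Both start with a letter smaller than $x$, and the resulting words are smaller than $w$.

\textbf{4.} Let $w=w(\fm)$. If the positions $i,i+1$ lie in one block, then $\Omega(x_{i+1},x_i)$ is an invertible multiple of $s_i-s_{i+1}-1$. By \eqref{quad}, all its multiples in $O_w$ lie in $O_{<w}+\widehat J$. We may therefore assume that $f$ depends only on $c$ and on the variables of the tops.

By \eqref{lead}, $e_\fm f$ is a sum of series each of which is symmetric in two adjacent equal blocks $\alpha,\beta$. It is enough to treat one summand. Formula \eqref{unit} shows that the ratio of $e_\fm$ to the series $e_{\{\alpha,\beta\}}$ of the subword $\alpha\beta$ is symmetric in $\alpha,\beta$. Hence $e_{\{\alpha,\beta\}}f$ is symmetric. By \eqref{lead}, $f$ is reducible with respect to $\alpha\beta$, and Step 2 completes the proof.
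\end{proof}

\section{From polynomials to entire functions}

We now return to $\cS_k$, with $k\ge2$, and express the map $\Sh$ on this space as a base change of the polynomial model.

\subsection{Interpolation}

Fix a total order on $\Pi$. A tuple $(\pi_1,\dots,\pi_k)$ determines the increasing list $(\pi^1,\dots,\pi^r)$ of its different entries, and their multiplicities $n_a$. All our spaces and maps split according to $r$, the $n_a$ and the ranks of the $\pi^a$. For each total rank there are finitely many summands. We fix one of them and denote by $\cP$ the corresponding set of lists.

Let $\cO$ be the space of rapidly decreasing functions on $\cP\times\CC^k$ which are entire in $s$. Our summand of $\cS_k$ is a sum of copies of $\cO$, one for each coloring of the $k$ positions. Its subspace of symmetric functions is $\cM=\cO^W$. Divided differences preserve $\cO$ by Proposition~\ref{division}, and they compute the coefficients of a function in a basis of $\CC[s]$ over $R^0$. Therefore
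\begin{equation}\label{free}
\cO=\CC[s]\otimes_{R^0}\cM .
\end{equation}

Take the degree bound $2k^2$ in Section~\ref{model}. We specialize $Z_{ab}(u)$ to the remainder of $Z_{\pi^a\pi^b}(u)$ modulo the polynomial
\[
\prod_{i,j=1}^k(u-s_i+s_j)(u-1+s_i-s_j).
\]
This polynomial is invariant under $u\mapsto1-u$, so the remainders satisfy $Z_{ab}(u)=Z_{ba}(1-u)$. They are symmetric in $s$. By Newton's formula, their coefficients are polynomials in the nodes and in the divided differences of $Z_{\pi^a\pi^b}$ at the nodes. These divided differences are entire in $s$, and are bounded by derivatives on the convex hull of the nodes. Hence the coordinates $c$ become moderate entire functions on $\cP\times\CC^k$, and $\cM$ becomes an $R$-module.

By construction $Z_{ab}(s_i-s_j)=Z_{\pi^a\pi^b}(s_i-s_j)$. In view of \eqref{free}, the functor $\otimes_R\cM$ thus turns $\Sh:V\to R$ into the map $\Sh$ on our summand of $\cS_k$. The image of $J\otimes_R\cM$ is the corresponding summand of $\cJ_k$.

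\subsection{Removing the nonadmissible points}

\begin{prop}\label{koszul}
Let $a_1,\dots,a_m$ be moderate entire functions on $\cP\times\CC^k$ such that $\sum_j|a_j|\ge N^{-C}$ in every tube. Then their Koszul complex with coefficients in $\cO$ is exact in all degrees.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the space of smooth functions on $\cP\times\CC^k$ all of whose derivatives are rapidly decreasing. The functions $a_j'=\overline{a_j}/\sum_i|a_i|^2$ are multipliers of $\mathcal E$, and $\sum_ja_ja'_j=1$. So the Koszul complex on $\mathcal E$ is exact. By the usual double complex argument, it remains to show that the Dolbeault complex of $\mathcal E$ is a resolution of $\cO$.

The induction on the number of variables in the Dolbeault--Grothendieck lemma reduces this to one variable, with functions taking values in a Fr\'echet space. We must solve $\bar\partial b=g$ in the class of smooth functions which decrease rapidly, with all derivatives, in vertical strips. Write $g=\sum_{j\in\ZZ}g_j$, where $g_j$ is supported in $|\re s-j|\le1$. The convolution $b_j$ of $g_j$ with the fundamental solution $e^{s^2}/(\pi s)$ belongs to our class and satisfies $\bar\partial b_j=g_j$.

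For $|j|\ge3$ the function $b_j$ is holomorphic in $|\re s|<|j|-1$. The functions
\[
b_{j,t}(s)=\sqrt{t/\pi}\int_\RR b_j(iy)\,e^{t(s-iy)^2}dy,\qquad t>0,
\]
are entire and belong to our class. Moving the contour to the vertical line through $s$, we see that $b_{j,t}\to b_j$ as $t\to\infty$ in all the seminorms of the strip $|\re s|\le|j|-2$. Hence for sufficiently large $t_j$ the series
\[
b=\sum_{|j|\le2}b_j+\sum_{|j|\ge3}(b_j-b_{j,t_j})
\]
converges in all seminorms and gives a solution.
\end{proof}

\begin{prop}\label{negl}
Let $T$ be a finite $R$-module whose completions at all admissible points vanish. Then $\Tor_j^R(T,\cM)=0$ for all $j\ge0$.
\end{prop}

\begin{proof}
Let $a_1,\dots,a_m$ generate the annihilator of $T$. On the space with coordinates $s,c$ consider the continuous semialgebraic function
\[
\rho=\min_{i\ne j}\Big(|Z(x_i,x_j)|+\operatorname{dist}\big(\re(s_i-s_j),\,\RR\setminus(0,1)\big)\Big).
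\]
A point is admissible exactly when $\rho>0$. So $\rho$ vanishes wherever all the $a_j$ do. By the \L ojasiewicz inequality, a power of $\rho$ is the product of $\sum_j|a_j|$ and a continuous semialgebraic function, and every such function has polynomial growth \cite[Section 2.6]{BCR}. Thus for some $M,M'$
\[
\rho^M\le(2+|s|+|c|)^{M'}\sum_j|a_j| .
\]

Now specialize $c$ as above. Let $u=s_i-s_j$, and let $u'$ be a nearest point with $\re u'\notin(0,1)$. Proposition~\ref{bounds} gives
\[
N^{-C}\le|Z(u')|\le|Z(u)|+N^C|u-u'| .
\]
Hence $\rho\ge N^{-C}$, and therefore $\sum_j|a_j|\ge N^{-C}$, in every tube. By Proposition~\ref{koszul}, the Koszul complex $\mathsf K$ of the $a_j$ is exact on $\cO$, and so also on its direct summand $\cM$.

Let $\mathsf L$ be a free resolution of $T$. Then $\mathsf K\otimes_R\mathsf L\otimes_R\cM$ is exact. Suppose that $j$ is the least index with $\Tor_j^R(T,\cM)\ne0$. The homology of this complex in degree $j$ is the quotient of $\Tor_j^R(T,\cM)$ by the images of the $a_i$. But the $a_i$ act on it by zero, which is a contradiction.
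\end{proof}

\subsection{Kernel and image of the symmetrization}

\begin{prop}\label{exact}
For every $k$ the map $\Sh:\cS_k\to\cW_k$ is surjective, and its kernel is $\cJ_k$.
\end{prop}

\begin{proof}
For $k\le1$ the map is the identity. For $k\ge2$ we work in the summand fixed above.

\textbf{1.} Let $\cO_\mu$ be the analogue of $\cO$ in the variables $\nu$, and put $\cM_\mu=\cO_\mu^{W_\mu}$. The forms $s_i-s_{i+1}-1$ defining the strings are a regular sequence on $\cO$, with quotient $\cO_\mu$. Indeed, restriction to one such hyperplane is surjective, since a function can be extended with a Gaussian factor. Its kernel is given by Proposition~\ref{division}, and we can proceed one hyperplane at a time.

By \eqref{free}, $\Tor_j^{R^0}(\CC[\nu],\cM)=\Tor_j^{\CC[s]}(\CC[\nu],\cO)$. This space is therefore $\cO_\mu$ for $j=0$ and zero for $j>0$. Taking $W_\mu$-invariants, and using that $R$ is free over $R^0$, we obtain
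\begin{equation}\label{tor}
R_\mu\otimes_R\cM=\cM_\mu,\qquad\Tor_j^R(R_\mu,\cM)=0\quad(j>0).
\end{equation}
The element $D_\mu$ acts on $\cM_\mu$ as the product of the factors \eqref{Dab} formed from the functions \eqref{Zdef}. This action is injective, and hence $\Tor_1^R(R_\mu/D_\mu R_\mu,\cM)=0$.

\textbf{2.} The images of the $F_\mu$ filter $R/I$ with successive quotients $\Delta_\mu R_\mu/\varphi_\mu(I\cap F_\mu)$. Such a quotient maps onto $R_\mu/D_\mu R_\mu$ by \eqref{incl}. The kernel of this map vanishes at the admissible points by Proposition~\ref{leading}. So Step 1 and Proposition~\ref{negl} give $\Tor_1^R(R/I,\cM)=0$.

It follows that $I\otimes_R\cM\to\cM$ is injective. The kernel of $\Sh$ on $V\otimes_R\cM$ is then the image of $K\otimes_R\cM$, where $K=\ker(\Sh:V\to R)$. By Propositions~\ref{straight} and~\ref{negl}, $(K/J)\otimes_R\cM=0$. Thus the kernel is the image of $J\otimes_R\cM$, as claimed.

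\textbf{3.} Let $G\in\cM$ satisfy \eqref{wheel}. We show that $\varphi_\mu(G)$ is divisible by $D_\mu$. Take two strings with $\ell_\alpha\ge\ell_\beta$, and at first substitute only $\alpha$. The result is divisible by each $Z(x,y)$, where $x\in\alpha^-$ and $y$ is one of the variables reserved for $\beta$. No two of these functions vanish on a common hypersurface. This is clear for different $y$, and for the same $y$ the condition $0<\re(s_x-s_y)<1$ determines $x$.

So the result is divisible by their product. After substituting the other strings we see that $D_{\alpha\beta}$ divides $\varphi_\mu(G)$. The function $D_{\alpha\beta}$ depends only on $\nu_\alpha-\nu_\beta$ and has no integer zeros. Therefore these functions are coprime to each other and to $\Delta_\mu$.

\textbf{4.} By \eqref{tor} and Proposition~\ref{filtr}, the spaces $\cF_\mu=F_\mu\otimes_R\cM$ form a filtration of $\cM$. The map $\varphi_\mu$ identifies its successive quotients with $\Delta_\mu\cM_\mu$. Let $G\in\cF_\mu$ satisfy \eqref{wheel}. By Step 3 and Proposition~\ref{division},
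\[
\varphi_\mu(G)\in D_\mu\Delta_\mu\cM_\mu .
\]
The cokernel of the inclusion \eqref{incl} is killed by $\otimes_R\cM$, by Propositions~\ref{leading} and~\ref{negl}. So there is $G'\in(I\cap F_\mu)\cM$ with $\varphi_\mu(G')=\varphi_\mu(G)$. The function $G'$ lies in the image of $\Sh$. Hence $G-G'$ satisfies \eqref{wheel} and lies in the preceding term of the filtration. Induction on $\mu$ proves surjectivity.
\end{proof}

\section{Presentation of the Hall algebra}

Combining Proposition~\ref{exact} with the formulas of Section 2, we arrive at our main result.

\begin{prop}\label{main}
Let $\FF$ be any number field.
\begin{itemize}
\item[(i)] The map $\Eis:\bigoplus_k\cS_k\to H$ is surjective, and its kernel is $\bigoplus_k\cJ_k$. Thus $H$ is generated by the cusp forms, with defining relations \eqref{quad} and \eqref{cubic}.
\item[(ii)] The transform \eqref{transform} continues analytically and gives an isomorphism of $H$ onto $\bigoplus_k\cW_k$, which is topological in each total rank. It takes the Hall product to
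\begin{equation}\label{shuffle}
\widehat{\Phi*\Psi}(\bx)=\sum\widehat\Phi(\bx_{\rm I})\,\widehat\Psi(\bx_{\rm II})\,\frac{\omega(\bx_{\rm I},\bx_{\rm II})}{\eta(\bx_{\rm I},\bx_{\rm II})},
\end{equation}
where the sum is over all partitions of $\bx$ into two subsets $\bx_{\rm I}$ and $\bx_{\rm II}$.
\end{itemize}
\end{prop}

\begin{proof}
Fix the total rank $n$. Consider a tube and the part of it where $\bx^\vee$ is dominant. Use (E1) and move powers of the Casimir operator onto $\Phi$ in \eqref{transform}. This bounds $N^M|\widehat\Phi(\bx)|$ there by a continuous seminorm of $\Phi\in H_n$, for every $M$.

Suppose that $\Phi$ lies in the image of $\Eis$. By \eqref{Sh} and Proposition~\ref{easy}, $\widehat\Phi$ extends to an element of $\bigoplus_k\cW_k$. By symmetry the same bounds hold in all the permuted regions. For every monomial $p(s)$ and fixed $\pi_1,\dots,\pi_k$, the supremum of $|p\,\widehat\Phi|$ over the imaginary parts is a logarithmically convex function of the real parts, by the three lines theorem. Any bounded set of real parts lies in the convex hull of finitely many points of the permuted regions. Hence the bounds hold in every tube.

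So the transform is continuous on the image of $\Eis$. This image is dense by (E2), and the target is complete. The transform therefore extends to a continuous map $H_n\to\bigoplus_k\cW_k$, still given by \eqref{transform} when $\bx^\vee$ is dominant. If $\widehat\Phi=0$, then $\Phi$ is orthogonal to all $\Eis f$, and by density $\Phi=0$.

Now let $\Phi\in H_n$ be arbitrary. By Proposition~\ref{exact}, $\widehat\Phi=\Sh f$ for some $f$, and injectivity gives $\Phi=\Eis f$. In the same way $\Eis f=0$ is equivalent to $\Sh f=0$, that is, to $f\in\bigoplus_k\cJ_k$. This proves (i).

The transform is surjective by \eqref{Sh} and Proposition~\ref{exact}, and its inverse is continuous by the open mapping theorem. Finally, $\Eis f*\Eis g$ is the image under $\Eis$ of the function $f(\bx)g(\bar y)/\eta(\bx,\bar y)$. Splitting the sum \eqref{Sh} into a sum over partitions and sums over permutations inside the two subsets gives \eqref{shuffle}.
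\end{proof}

\subsection{Degree three and the spherical algebra of $\overline{\Spec\ZZ}$}

To compare with \cite{KSV2}, let us determine which cubic relations are independent of the quadratic ones.

\begin{prop}\label{three}
For $k=3$, the element \eqref{cubic} with coefficient $g(x,y,z)$ lies in $\cQ_3$ if and only if $g(x,y,x-1)$ is divisible by $Z(x,y)$. Consequently
\begin{equation}\label{zeros}
\cJ_3/\cQ_3\cong\cS_2/Z\cS_2 .
\end{equation}
\end{prop}

\begin{proof}
Every $f\in\cQ_3$ has the form $\Omega(x_2,x_1)f_1+\Omega(x_3,x_2)f_2$. So $f(x,x-1,y)$ is divisible by $Z(y,x-1)=Z(x,y)$. If $f$ is the element \eqref{cubic}, then its second and third terms vanish at $(x,x-1,y)$, because any contribution from them contains $\nn(x-1,x)$. Therefore
\[
f(x,x-1,y)=Z(x-1,x)\,\nn(y,x-1)\,\Omega(y,x)\,g(x,y,x-1).
\]
The factor in front of $g$ does not vanish at the zeros of $Z(x,y)$. This proves necessity.

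Conversely, let $g(x,y,x-1)$ be divisible by $Z(x,y)$. By Proposition~\ref{division},
\[
g=(s_x-s_z-1)g_1+Z(x,y)g_2,\qquad g_1,g_2\in\cS_3 .
\]
After multiplication by $s_x-s_z-1$, the first two coefficients in \eqref{cubic} contain $\Omega(z,x)\Omega(y,x)$ and $\Omega(z,x)\Omega(z,y)$. Quadratic relations then bring both terms to the bracket $[z,y,x]$. After multiplication by $Z(x,y)$, the last two coefficients contain $\Omega(x,y)\Omega(z,y)$ and $\Omega(x,y)\Omega(x,z)$. Both terms can then be brought to $[x,z,y]$. In each case the total coefficient of the remaining bracket is zero, since all our relations vanish when $[\bx_\sigma]$ is replaced by $\omega(\bx_\sigma)$.

The restriction $g\mapsto g(x,y,x-1)$ is onto $\cS_2$, and \eqref{zeros} follows.
\end{proof}

By Proposition~\ref{division}, $Z\cS_2$ consists of the functions which vanish, with the right multiplicity, when $s_x-s_y$ is a zero of $L(u,\pi_x\times\tilde\pi_y)$ in the open critical strip. Thus every nontrivial zero contributes to \eqref{zeros}, and nothing else does.

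Now take $\FF=\QQ$ and keep only the tuples in which all $\pi_i$ are the trivial character. By Proposition~\ref{main}(ii), the corresponding part of $H$ is closed. It is the closure of the spherical Hall algebra of \cite{KSV2}. Here $Z$ is the Riemann $\xi$-function times a nowhere vanishing factor, and \eqref{zeros} is the Schwartz version of the description of cubic relations given there. Proposition~\ref{main}(i) shows that no new relations appear in any degree $k\ge4$.

\section*{Conclusion}

We have shown that the Hall algebra of a number field is presented by the functional equations of Eisenstein series together with one family of cubic relations, governed by the zeros of the Rankin--Selberg $L$-functions. The same zeros determine, through the wheel conditions, which entire functions are transforms of Schwartz functions on the spaces $X_n$.

The results concern functions which are unramified at all places, and we have not treated higher level. Sections 3--5 use only the functional equation \eqref{FE} and the two bounds of Proposition~\ref{bounds}. They therefore apply to any other family of entire functions with these properties.

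\end{document}
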